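\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\VV}{{\mathbb V}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}
\title[Generic Torelli theorem for elliptic surfaces]{Generic Torelli theorem for elliptic surfaces\\[5pt] with a section}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a very general elliptic surface with a section, nonconstant $j$-invariant and $p_g\ge 2$ is determined by the rational Hodge structure on its second cohomology. The genus of the base curve is arbitrary. This settles the remaining cases of the generic Torelli problem for elliptic surfaces with a section and nonconstant $j$-invariant: the period map is generically injective unless $p_g=0$ or $p_g=q=1$.
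\end{abstract}

\maketitle

\section{Introduction}

This paper is about the Torelli problem for complex elliptic surfaces with a section. We prove that if $X$ is a very general such surface with nonconstant $j$-invariant and $p_g\ge2$, then no other elliptic surface with a section has the same Hodge structure on $H^2(-,\Q)$ as $X$. Neither the lattice nor the polarization is needed. In particular, the usual period map is generically injective.

The discrete invariants of an elliptic surface $X\to C$ are the genus $g$ of $C$ and the integer $d=\chi(\cO_X)$. For $d\ge1$ one has $q=g$ and $p_g=d+g-1$. The case $(g,d)=(0,1)$ is that of rational surfaces, which have no periods, and the case $(0,2)$ is covered by the Torelli theorem for K3 surfaces \cite{PSS}. Chakiris \cite{Ch} proved the generic Torelli theorem for $g=0$. Some forty years later Shepherd-Barron \cite{SB} proved it when $p_g\ge q+3$ and $8p_g>10(q-1)$, that is, when $d\ge4$ and $g\le 4d$. On the negative side, Engel, Greer and Ward \cite{EGW} showed that for $(g,d)=(1,1)$ the period map is dominant of degree larger than one. To our knowledge the problem was open for the other irregular surfaces with $d\le3$, and for all $g>4d$; thus, for each $d$, all but finitely many genera were left. For the infinitesimal Torelli problem we refer to \cite{Sa,Kl}.

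Shepherd-Barron shows that the derivative of the period map determines the images, under the canonical map of $X$, of the $10d+2g-2$ points where the classifying map from $C$ to the stack of elliptic curves ramifies. He then recovers $C$ as the intersection of the quadrics through these points. This cannot work in general. For large $g$ the number of points is less than twice the degree of the curve, and for small $d$ the canonical map need not embed $C$ at all.

We also start from the derivative of the period map, following the strategy of Donagi \cite{Do,CDT}, which Voisin \cite{Vo} has used with rational coefficients. However, we extract from it only the following fact: a local correspondence which preserves periods must transform each of the moving branch values of the $j$-function separately. The rest of the argument is global. Two branch values collide with infinite monodromy exactly when their local monodromies in an auxiliary finite covering are equal. Such a pair can be carried around the $j$-line without changing the rest of the covering. By testing it against a third branch value we recover the whole covering, and with it the surface.

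Section \ref{coverings} describes general elliptic surfaces by means of coverings of the line whose monodromy consists of signed permutations, and shows that a suitable pair of branch values exists as soon as $g\ge1$. In Section \ref{torelli} we compute the derivative of the period map and the local monodromies, and then prove the main result, Theorem \ref{main}. The case $g=0$, where the statement with rational coefficients strengthens that of Chakiris, has a separate short proof. We end with the list of the pairs $(g,d)$ for which the period map is generically injective. For large $g$ the moduli space also has components consisting of surfaces with constant $j$-invariant; the Torelli problem within those components is not considered here.

\section{Elliptic surfaces and branched coverings}\label{coverings}

We work over $\C$. For the standard facts about elliptic surfaces used below see \cite{Mi}.

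\subsection{Preliminaries and notation}
By an \emph{elliptic surface} we mean a smooth projective surface $X$ with a relatively minimal elliptic fibration $f\colon X\to C$ and a section. Put $L=f_*\omega_{X/C}$. The \emph{type} of $X$ is the pair $(g,d)$, where $g$ is the genus of $C$ and $d=\deg L=\chi(\cO_X)$. The signature of $X$ is $-8d$. We assume $d\ge1$ and set
$$n=12d,\qquad N=10d+2g-2 .$$
Let $H(X)\subset H^2(X,\Q)$ be the orthogonal complement of the section and of a fibre. It is a polarized Hodge structure, with
$$H^{2,0}=H^0(C,K_C\otimes L),\qquad \dim H^{2,0}=d+g-1,\qquad \dim H^{1,1}=N .$$
If all fibres are irreducible, then $H(X)=H^1(C,\VV)$, where $\VV=R^1f_*\Q$.

The surface has a Weierstrass equation $y^2=x^3+ax+b$ with $a\in H^0(L^4)$ and $b\in H^0(L^6)$. We use the normalized $j$-invariant
$$J=\frac{4a^3}{4a^3+27b^2}\colon C\to\PP^1 .$$
Let $\cF_{g,d}$ be the coarse moduli space of the surfaces of type $(g,d)$ with nonconstant $J$, see \cite{Se}. A point of $\cF_{g,d}$ is \emph{very general} if it lies outside a countable union of nowhere dense closed subvarieties. We do not need to know whether $\cF_{g,d}$ is irreducible.

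We fix the rational elliptic surface
$$\cE\colon\quad y^2=x^3-3u(u-1)^3x+2u(u-1)^5 .$$
It has $J=u$, and singular fibres of types $II$, $III^*$, $I_1$ over $0,1,\infty$. A surface $X$ with nonconstant $J$ is a quadratic twist of $J^*\cE$. The pairs consisting of a general point $p\in C$ and an isomorphism of elliptic curves $X_p\to\cE_{J(p)}$ form a double covering of an open subset of $C$, hence a branched covering $\Omega\to\PP^1$ with an involution, denoted $-1$. We call $\Omega$ the \emph{signed covering} of $X$. It determines $C$, $J$ and the twist, and therefore $X$.

\subsection{Simple surfaces}

\begin{defin}
An elliptic surface is \emph{simple} if its singular fibres are all of type $I_1$, all ramification indices of $J$ over $0$ are $3$, all those over $1$ are $2$, and over every other branch value there is just one ramification point, of index $2$.
\end{defin}

In this case $J$ has degree $n$ and is unramified over $\infty$. By the Riemann--Hurwitz formula it has $N$ branch values $t_1,\dots,t_N$ besides $0$ and $1$. We denote by $p_i\in C$ the ramification point over $t_i$.

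\begin{lemma}\label{dense}
The surfaces which are not simple form a subset of $\cF_{g,d}$ of dimension less than $N$. Every component of $\cF_{g,d}$ has dimension $N$.
\end{lemma}

\begin{proof}
Let $T\subset\PP^1-\{0,1,\infty\}$ consist of the critical values of $J$ and the values of $J$ at the fibres of type $I_0^*$. The signed covering has degree at most $2n$ and is unramified outside $T\cup\{0,1,\infty\}$. So $T$ determines $X$ up to finitely many choices.

Put $\Delta=4a^3+27b^2$ and $w=2a\,db-3b\,da$. Then $w$ is a nonzero section of $K_C\otimes L^{10}$, which has degree $N$, and $dJ=-108\,a^2b\,w/\Delta^2$. Moreover $w$ vanishes at every additive fibre, and has a multiple zero at a fibre of type $I_0^*$. Hence every element of $T$ is the value of $J$ at a zero of $w$, and $|T|\le N$. If $|T|=N$, the zeros of $w$ are simple, and $J$ takes on them distinct values, different from $0,1,\infty$. Then there is no additive fibre, and $w$ is nonzero at the zeros of $a$, $b$ and $\Delta$. These zeros are therefore simple, and $X$ is simple. This proves the first claim, and the bound $\dim\cF_{g,d}\le N$.

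The stack of pairs $(C,L)$ has dimension $4g-4$. Locally on it, the pairs $(a,b)$ form the kernel of a map of vector bundles whose ranks differ by $\chi(L^4)+\chi(L^6)=10d+2-2g$. So every component of $\cF_{g,d}$ has dimension at least $N$.
\end{proof}

Let $W$ be the group of signed permutations of a basis $e_1,\dots,e_n$ of $\R^n$. By a \emph{reflection} in $W$ we always mean the reflection in one of the roots $\pm e_i\pm e_k$ of $D_n$. Over each transposition in $S_n$ there are two reflections, and they commute. The reflections generate the Weyl group $W(D_n)$, and form a single conjugacy class in it.

The signed covering of a simple surface has a monodromy representation
$$\rho\colon\pi_1(\PP^1-\{0,1,\infty,t_1,\dots,t_N\})\to W ,$$
whose image in $S_n$ is transitive. The local monodromies of $\cE$ at $0$ and $1$ have orders $6$ and $4$. Hence the loops $y_0,y_1,y_\infty,x_i$ around $0,1,\infty,t_i$ satisfy
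\begin{equation}\label{local}
\rho(y_0)^3=\rho(y_1)^2=-1,\qquad \rho(y_\infty)=1,\qquad \rho(x_i)\text{ is a reflection},
\end{equation}
and the images of $y_0$ and $y_1$ in $S_n$ have no fixed points. Conversely, every such $\rho$ comes from a simple surface. So the simple surfaces with labelled branch values form a finite unramified covering $\cH$ of
$$\cB=\{t\in(\PP^1-\{0,1,\infty\})^N : t_i\ne t_k\text{ for }i\ne k\}.$$
A simple surface deforms along any path in $\cB$, and the path defines a parallel transport of $H(X)$. While the $t_i$ stay inside given discs, the part of the surface lying over the complement of the discs does not change.

\begin{lemma}\label{group}
\begin{enumerate}
\item Let $C\to\PP^1$ be a connected covering of degree $n$, ramified as the function $J$ of a simple surface, with at least one branch value besides $0$ and $1$. Then its monodromy group is $S_n$.
\item For a simple surface, the normal closure of any $\rho(x_i)$ in the image of $\rho$ is $W(D_n)$.
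\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $C\to C'\to\PP^1$ be a factorization with $\deg(C/C')>1$. If $C'$ were ramified over some $t_i$, the total ramification of $C$ over $t_i$ would be at least $2$. So $C'\to\PP^1$ is branched at most over $0$ and $1$. It is then cyclic, of degree dividing $3$ and $2$, hence trivial. The monodromy group is thus primitive. It contains a transposition, so it is $S_n$.

(2) By (1), the conjugates of $\rho(x_i)$ include a reflection over each transposition. After changing the signs of some $e_k$, the normal closure contains the permutation matrices $S_n$. If it contains a further reflection, it is $W(D_n)$. Otherwise it equals $S_n$, and the image of $\rho$ lies in its normalizer $\{\pm1\}\times S_n$. In this group $-1$ is not a square, which contradicts \eqref{local}.
\end{proof}

\subsection{Matching arcs}\label{arcs}
An \emph{arc} will be an embedded path in $\PP^1$ which joins two of the $t_i$ and avoids the others, as well as $0,1,\infty$. It defines loops $x,x'$ around its ends, based at its midpoint. We say that the arc is \emph{circular} if $\rho(x)$ and $\rho(x')$ have the same image in $S_n$. Equivalently, its preimage in $C$ contains a circle $c$. The preimage of a small disc around the arc then consists of discs and one annulus, with core $c$. Replacing the annulus by two discs gives a covering $C_0\to\PP^1$ with two fewer branch values. The curve $C_0$ is connected if and only if $c$ does not separate $C$, and in this case we call the arc \emph{nonseparating}.

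\begin{defin}
An arc is \emph{matching} if $\rho(x)=\rho(x')$.
\end{defin}

On the circle of a circular arc the monodromy of $\VV$ is $1$ if the arc is matching, and $-1$ otherwise.

We shall use a standard device from the theory of Hurwitz spaces (see for instance \cite{GHS}). Suppose that $t_1$ and $t_2$ are joined by a matching arc, and shrink the arc into a small disc. Outside this disc $\Omega$ agrees with a signed covering $\Omega_0$ which is unramified over the disc. The surface is determined by $t_1,t_2$, the covering $\Omega_0$, and a reflection $r$ of its fibre over the disc. We may move the disc along any path avoiding $0,1,\infty,t_3,\dots,t_N$. Then $\Omega_0$ stays fixed, and $r$ is transported along the path. We refer to this operation as \emph{moving the pair}.

The next Lemma is purely topological. Related statements are in \cite{GK,Wa}; we give a direct proof.

\begin{lemma}\label{topological}
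Let $J\colon C\to\PP^1$ be a connected branched covering, with arbitrary ramification over $0$ and $1$, and with one ramification point of index $2$ over each of the other branch values $t_i$. If $C$ has positive genus, there is a nonseparating circular arc.
\end{lemma}

\begin{proof}
The point $\infty$ plays no role, since an arc can be pushed off it. It is enough to find some circular arc. Indeed, if its circle separates $C$, one component of $C_0$ has positive genus. By induction on the number of the $t_i$, this component has a nonseparating circular arc. After being pushed off the first arc and off the remaining branch values, it is a nonseparating circular arc for $C$.

We recall a fact about simple coverings of a disc. A system of disjoint paths from a base point to the branch values gives a sequence of transpositions, which we view as the edges of a graph on the set of sheets. The system can be changed by Hurwitz moves. If two sheets $\alpha\ne\beta$ are joined by a path in the graph, the moves can produce the transposition $(\alpha\,\beta)$; if the graph has a cycle, they can produce two equal transpositions. To see this, bring the edges of the path or cycle, unchanged, to the front of the sequence. Move the first of them, $\tau$, to the right until it meets an edge $\tau'$ sharing a vertex with it. If $\tau\neq\tau'$, the move $(\tau,\tau')\mapsto(\tau\tau'\tau,\tau)$ shortens the path or cycle.

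Let $e$ be an embedded path from $0$ to $1$ avoiding the $t_i$. We call the components of $C-J^{-1}(e)$ regions; they are coverings of the disc $\PP^1-e$. If a region is not a disc, its graph has a cycle by Riemann--Hurwitz, and we obtain a circular arc. So assume that all regions are discs, for every $e$.

Choose a one-holed torus in $C-J^{-1}\{0,1\}$. The intersection number with $J^{-1}(e)$ is a homomorphism $\Z^2\to\Z$ on its first homology, and vanishes on some primitive class. Hence there is a nonseparating simple closed curve $c$ in $C-J^{-1}\{0,1\}$, transverse to $J^{-1}(e)$, with intersection number zero. Among all such pairs $(e,c)$ choose one with the least number of crossings. This number is positive, because the regions are discs. So there are two consecutive crossings with opposite signs. Between them, $c$ runs through a region $R$ from a lift $\alpha$ to a lift $\beta$ of the same side of $e$.

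If $\alpha=\beta$, this piece of $c$ cuts off a half-disc from $R$. An isotopy across an innermost such half-disc removes two crossings, a contradiction.

Let $\alpha\ne\beta$. By the fact recalled above, there is an embedded path $\sigma$, from that side of $e$ to some $t_i$, whose transposition is $(\alpha\,\beta)$. The preimage of $\sigma$ consists of a chord of $R$ from $\alpha$ to $\beta$, and of disjoint segments having one end on $J^{-1}(e)$ and the other inside a region. Since $R$ is a disc, an isotopy preserving $J^{-1}(e)$ carries our piece of $c$ onto the chord. A second isotopy, fixing $J^{-1}(e)$ and the chord, pushes $c$ off the segments across their free ends. Now modify $e$ by a thin finger which runs along $\sigma$ and around $t_i$. The two crossings at the ends of the chord disappear, and no new crossing is created. This again contradicts minimality.
\end{proof}

\begin{prop}\label{pair}
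Let $g\ge1$. Every connected component of $\cH$ contains a surface with a nonseparating matching arc, and is preserved by all permutations of the labels $1,\dots,N$.
\end{prop}

\begin{proof}
Take a nonseparating circular arc, say between $t_1$ and $t_2$, and shrink it into a small disc. Moving the disc leaves $C_0\to\PP^1$ unchanged and transports the transposition of the arc. By Lemma \ref{group}(1), applied to $C_0$, we can move the disc next to $t_3$ in such a way that $t_1,t_2,t_3$ have the same transposition. Two of the three reflections are then equal, which gives a matching arc. Deleting its ends leaves a covering with the same monodromy as $C_0$, so this arc is nonseparating.

Rename its ends $t_1,t_2$. By Lemma \ref{group}(2), applied to $\Omega_0$, we can move the pair next to any $t_k$, $k\geq3$, so that $r$ becomes the reflection at $t_k$. Thus, for each $k\ne2$, our component contains a surface with a matching arc from $t_2$ to $t_k$. The half twist along that arc leads back to the same surface, with the labels $2$ and $k$ exchanged. So the component is preserved by the transpositions $(2\,k)$, and these generate $S_N$.
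\end{proof}

\section{The Torelli theorem for the general elliptic surface}\label{torelli}

From now on we assume $p_g=d+g-1\ge2$.

\subsection{The derivative of the period map}
Let $X_t$ be the deformation of a simple surface over a small polydisc in $\cB$. The Gauss--Manin connection in the direction $\partial_i=\partial/\partial t_i$ induces a linear map
$$\bar\nabla_i\colon H^{2,0}\to H^{1,1}.$$
Let $\ev_i\colon H^0(K_C\otimes L)\to\C$ be the evaluation at $p_i$, with respect to some local trivialization.

\begin{lemma}\label{separate}
On a dense Zariski open subset $\cH^\circ\subset\cH$, the functionals $\ev_i$ and $\ev_k$ are linearly independent for all $i\ne k$.
\end{lemma}

\begin{proof}
If $g=0$, the bundle $K_C\otimes L=\cO(d-2)$ is very ample. Let $g\ge1$, and suppose that $\ev_i\wedge\ev_k$ vanishes on a component of $\cH$ for one pair $i\ne k$. By Proposition \ref{pair} it vanishes there for all pairs. The $\ev_i$ then span a space of dimension at most one. Since $p_g\ge2$, some nonzero section of $K_C\otimes L$ vanishes at $p_1,\dots,p_N$. This is impossible, as $2g-2+d<N$.
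\end{proof}

The following result is due to Shepherd-Barron \cite{SB}, under a numerical restriction on $(g,d)$. We include a proof that applies to all types.

\begin{prop}\label{ivhs}
At a point of $\cH^\circ$ there is a basis $\eta_1,\dots,\eta_N$ of $H^{1,1}$ such that $\bar\nabla_i\omega=\ev_i(\omega)\,\eta_i$. Consequently the period map is an immersion there, and $\sum c_i\bar\nabla_i$ has rank one if and only if exactly one $c_i$ is nonzero.
\end{prop}

\begin{proof}
Let $\cV$ be the canonical extension to $C$ of the flat bundle associated with $\VV$. Its connection $\nabla$ has logarithmic poles with nilpotent residues over $\infty$, and there is an exact sequence $0\to L\to\cV\to L^{-1}\to0$. Put $C^\circ=C-J^{-1}(\infty)-\{p_1,\dots,p_N\}$. An element $\omega\in H^0(K_C\otimes L)$ is a closed $\cV$-valued $1$-form, and it represents the restriction of the corresponding class of $H(X)_\C$ to $H^1(C^\circ,\VV_\C)$.

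Let $\omega$ depend holomorphically on $t$. Away from the $p_k$ the family is trivial, so we may differentiate $\omega$ keeping $J$ fixed. The result $\partial_i\omega$ is a holomorphic section of $K_C\otimes L$ outside the $p_k$. On $C^\circ$ it represents the Gauss--Manin derivative of the class of $\omega$.

Near $p_k$ choose a coordinate $z$ with $J=t_k+z^2$, and a generator $\varepsilon$ of $L$ pulled back from $\cE$. Write $\omega=F(z,t)\,dz\otimes\varepsilon$. At fixed $J$ we have $\partial_kz=-1/(2z)$, and $\partial_iz=0$ for $i\ne k$. Thus $\partial_i\omega$ is holomorphic at $p_k$ for $k\ne i$, while at $p_i$
\begin{equation}\label{pole}
\partial_i\omega=\Bigl(\frac{F(0,t)}{2z^2}+\text{holomorphic}\Bigr)dz\otimes\varepsilon .
\end{equation}
The restriction from $H(X)$ to $H^1(C^\circ,\VV)$ is injective. So $\bar\nabla_i\omega=0$ whenever $\ev_i(\omega)=0$, that is, $\bar\nabla_i=\ev_i\otimes\,\eta_i$ for some $\eta_i\in H^{1,1}$.

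Since $\dim H^{1,1}=N$, it remains to show that the $\eta_i$ are independent. Choose $\omega$ with all $\ev_i(\omega)\ne0$, and suppose that $\sum c_i\bar\nabla_i\omega=0$. Then
$$\sum c_i\,\partial_i\omega+\omega'=\nabla s$$
for some $\omega'\in H^0(K_C\otimes L)$ and some holomorphic section $s$ of $\cV$ on $C^\circ$. Near $p_i$, the section $\varepsilon$ is flat modulo $z^2$, being pulled back by $J$. By \eqref{pole}, $s$ is there the sum of a constant multiple of $\varepsilon/z$ and a holomorphic section. Near a point over $\infty$ the form $\nabla s$ is holomorphic. Because the residue is nilpotent, this form has a local primitive in $\cV$, and every single-valued flat section lies in $\cV$. So $s$ is holomorphic there.

The image of $s$ in $L^{-1}$ is therefore holomorphic on all of $C$, and it vanishes since $d>0$. Thus $s$ takes values in $L$, and $\nabla s$ in $K_C\otimes L$. The Kodaira--Spencer map $L\to K_C\otimes L^{-1}$ is nonzero on $C^\circ$, as $J$ is not constant. Hence $s=0$, and \eqref{pole} gives $c_i=0$ for all $i$.

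Finally, the rank of $\sum c_i\bar\nabla_i$ is the dimension of the span of those $\ev_i$ for which $c_i\ne0$. The last assertions now follow from Lemma \ref{separate}.
\end{proof}

\subsection{Local monodromy}
We say that a loop $\ell$ in $\cB$ \emph{preserves the periods} of $X$ if the parallel transport along $\ell$, from $H(X)$ to the cohomology of the deformed surface, is an isomorphism of Hodge structures. An arc $\gamma$ defines a loop $\ell_\gamma$ in $\cB$, the full twist of its two ends around each other.

\begin{lemma}\label{twist}
An arc $\gamma$ is matching if and only if no positive power of $\ell_\gamma$ preserves the periods.
\end{lemma}

\begin{proof}
Let $A\subset C$ be the preimage of a small open disc around $\gamma$. Along $\ell_\gamma$ nothing changes outside $A$. The signed covering extends over the disc in finitely many ways, so some power of $\ell_\gamma$ leads back to $X$, by an isomorphism which is the identity over $C-A$.

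Suppose that $\gamma$ is not matching. Each component of $A$ is a disc, or an annulus on which $\VV$ has monodromy $-1$. So $H^1_c(A,\VV)=0$, and $H(X)$ injects into $H^1(C-A,\VV)$. The above power of $\ell_\gamma$ then acts as the identity on $H(X)$, and preserves the periods.

Suppose that $\gamma$ is matching. Then $\ell_\gamma$ itself leads back to $X$. It acts on $C$ as the square of the Dehn twist along the circle $c$, and $\VV$ is trivial on $A$, with fibre $V\simeq\Q^2$ on the annulus. If $T$ is the monodromy, $T-1$ is $\pm2$ times the composition
$$H(X)\longrightarrow H^1(A,\VV)\simeq V\simeq H^1_c(A,\VV)\longrightarrow H(X).$$
On each component of $C-A$ the monodromy group of $\VV$ has finite index in $SL_2(\Z)$, so $H^0(C-A,\VV)=0$. Hence the last map is injective. The first map is its transpose under Poincar\'e duality, and so is surjective. Moreover the natural map $H^1_c(A,\VV)\to H^1(A,\VV)$ is zero. Therefore $T\ne1$ and $(T-1)^2=0$, so $T$ has infinite order. An automorphism of a polarized integral Hodge structure has finite order. So no positive power of $T$ preserves the Hodge structure.
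\end{proof}

\begin{lemma}\label{infinity}
Let $t_1$ be close to $\infty$, and let $\ell$ be the loop in which $t_1$ turns once around $\infty$. There is no nonempty open set of such surfaces for all of which $\ell$ preserves the periods.
\end{lemma}

\begin{proof}
Since $\rho(y_\infty)=1$, the family of signed coverings extends across $t_1=\infty$. Near $p_1$ we can write $1/J=1/t_1+z^2$, and near the node of its fibre at infinity $\cE$ has local equation $xy=1/u$. So at $t_1=\infty$ the surface acquires one ordinary double point, with smoothing $xy=z^2+1/t_1$. By the Picard--Lefschetz formula, $\ell$ acts as the reflection in a class $\delta\in H(X)$ with $\delta^2=-2$.

If this reflection preserves the Hodge structure on an open set, then $\delta$ is of type $(1,1)$ there. Differentiating $\langle\delta,\omega\rangle=0$ at a point of $\cH^\circ$ gives $\langle\delta,\eta_i\rangle=0$ for all $i$. By Proposition \ref{ivhs} we get $\delta=0$, a contradiction.
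\end{proof}

\subsection{The Torelli theorem}
We can now state the main result.

\begin{thm}\label{main}
Let $d\ge1$ and $d+g-1\ge2$, and let $X$ be a very general point of $\cF_{g,d}$. Let $Y$ be any relatively minimal elliptic surface with a section. If $H^2(X,\Q)$ and $H^2(Y,\Q)$ are isomorphic as Hodge structures, then $X$ and $Y$ are isomorphic as elliptic surfaces.
\end{thm}

The proof rests on three Lemmas, which share the following hypothesis.

\medskip
\noindent$(\ast)$\quad \emph{$X_t$ and $Y_s$ are the local deformations, over polydiscs in $\cB$, of two simple surfaces of type $(g,d)$. The map
$$\psi(t)=(\psi_1(t_1),\dots,\psi_N(t_N))$$
is an isomorphism between the polydiscs, and each $\psi_i$ is an algebraic function. There is an isomorphism $\varphi\colon H(X_t)\to H(Y_{\psi(t)})$ of variations of rational Hodge structure.}
\medskip

The hypothesis is symmetric in $X$ and $Y$. Suppose that $\psi$ continues analytically along a path in $\cB$, with values in $\cB$. Then $\varphi$ continues by parallel transport, and it remains a morphism of Hodge structures because the Hodge filtrations vary holomorphically. In particular, if $\psi$ returns to itself along a loop $\ell$, then
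\begin{equation}\label{transfer}
\ell\text{ preserves the periods of }X\iff\psi\circ\ell\text{ preserves those of }Y .
\end{equation}

\begin{lemma}\label{moebius}
Assume $(\ast)$. If all the $\psi_i$ are equal to one M\"obius transformation $\mu$ which fixes $0$ and $1$, then $\mu$ is the identity.
\end{lemma}

\begin{proof}
Suppose that $\mu(\infty)\ne\infty$. Move $t_1$ close to $\infty$, and let $\ell$ be the loop of Lemma \ref{infinity}. Along $\psi\circ\ell$ the point $s_1$ turns around $\mu(\infty)$, which is different from $0,1,\infty,s_2,\dots,s_N$. So $\psi\circ\ell$ is contractible in $\cB$. By \eqref{transfer}, $\ell$ preserves the periods on an open set, contrary to Lemma \ref{infinity}.
\end{proof}

\begin{lemma}\label{irregular}
Assume $(\ast)$ and $g\ge1$. Then $\psi$ is the identity and $X_t\simeq Y_t$.
\end{lemma}

\begin{proof}
Choose a finite set $\Sigma\supset\{0,1,\infty\}$ outside which every branch of every $\psi_i$ is holomorphic, is locally invertible, and omits the values $0,1,\infty$. Let $\cB^*\subset\cB$ be the dense Zariski open set where all $t_i\notin\Sigma$, and where $\alpha(t_i)\ne\beta(t_k)$ for all $i\ne k$ and all branches $\alpha,\beta$ of any of $\psi_1,\dots,\psi_N$. The data in $(\ast)$ continue along every path in $\cB^*$, and it suffices to prove the Lemma after such a continuation. We tacitly perturb paths so that they lie in $\cB^*$.

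\smallskip
\emph{Step 1. Let $t\in\cB^*$, and let $D$ be a disc disjoint from $\Sigma$ which contains $t_k$, $t_l$ and no other $t_i$. If an arc in $D$ is matching for $X$, then $\psi_k=\psi_l$ on $D$.}

Move $t_k$ inside $D$ until it is very close to $t_l$, and let $\ell$ be the loop in which $t_k$ turns around $t_l$. By Lemma \ref{twist} it does not preserve the periods of $X$. So $\psi\circ\ell$ is not contractible in $\cB$. Along this loop $s_k$ turns around $\psi_k(t_l)$. By the definition of $\cB^*$, this point differs from $0,1,\infty$ and from all $s_i$ with $i\ne k,l$. Hence it equals $s_l=\psi_l(t_l)$. As $t_l$ can be varied, $\psi_k=\psi_l$.

\smallskip
\emph{Step 2. All the $\psi_i$ are equal to one M\"obius transformation $\mu$.}

By Proposition \ref{pair} we may assume that $t_1$ and $t_2$ are joined by a nonseparating matching arc, contained in a small disc. By Step 1, $\psi_1$ and $\psi_2$ are the same germ $\mu$. Let $\Omega_0$ and $r$ be as in Section \ref{arcs}, put
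$$P=\PP^1-\Sigma-\{t_3,\dots,t_N\},$$
and let $\rho_0\colon\pi_1(P)\to W$ be the monodromy of $\Omega_0$.

Fix $k\ge3$, and let $\sigma$ be any path in $P$ from the pair to a point near $t_k$. Suppose first that $\sigma$ transports $r$ to the reflection $r_k$ at $t_k$. Moving the pair along $\sigma$ creates a matching arc from $t_2$ to $t_k$. By Step 1, the continuation of $\mu$ along $\sigma$ is $\psi_k$.

For arbitrary $\sigma$, we can reach this situation by composing $\sigma$ with a loop in the normal closure of $x_k$ in $\pi_1(P)$. Indeed, $\Omega_0$ is the signed covering of a simple surface of type $(g-1,d)$. So by Lemma \ref{group}(2) this normal closure maps onto $W(D_n)$, which is transitive on the reflections. But $t_k\notin\Sigma$, so such a loop acts trivially on the branches of $\mu$. It follows that \emph{every} continuation of $\mu$ to a neighbourhood of $t_k$ equals $\psi_k$.

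Thus $\mu$ is a single-valued algebraic function, that is, a rational function, and all the $\psi_i$ are equal to it. By the symmetry of $(\ast)$ its local inverse is also rational. So $\mu$ has degree one.

\smallskip
\emph{Step 3. The signed coverings of $X$ and $Y$ correspond under $\mu$, and $\mu$ fixes $0$ and $1$.}

Pull back the signed covering of $Y$ by $\mu$. By Lemma \ref{twist} and \eqref{transfer}, an arc avoiding $\Sigma$ is matching for this pullback if and only if it is matching for $X$. In particular the pullback is also given by a signed covering $\Omega_0'$, unramified over $P$, and a reflection $r'$. Let $\rho_0'$ be the monodromy of $\Omega_0'$.

Place the pair and the base point of $P$ near $t_3$, in such a way that $r=\rho_0(x_3)$. The short arc from $t_2$ to $t_3$ is matching, so $r'=\rho_0'(x_3)$. Hence the image of $\rho_0'$ is the whole monodromy group of the signed covering of $Y$. By Lemma \ref{group}(2), the images of both $\rho_0$ and $\rho_0'$ act transitively, by conjugation, on the set of reflections.

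Now move the pair around an arbitrary loop $w\in\pi_1(P)$, and consider the short arc from $t_2$ to $t_3$ again. It is matching for one covering exactly when it is matching for the other. This says that
$$\rho_0(w)\text{ commutes with }r\iff\rho_0'(w)\text{ commutes with }r' .$$
The two transitive actions of $\pi_1(P)$ have the same stabilizer. So the rule
$$\kappa\bigl(\rho_0(wx_3w^{-1})\bigr)=\rho_0'(wx_3w^{-1})$$
defines a permutation $\kappa$ of the set of reflections which intertwines the two actions. In particular $\kappa(vv'v)=\kappa(v)\kappa(v')\kappa(v)$ for any two reflections $v,v'$, and $v,v'$ commute if and only if $\kappa(v),\kappa(v')$ do.

Thus $\kappa$ sends the simple reflections of $D_n$ to reflections with the same Coxeter diagram. This diagram is a tree, so their roots can be chosen to have the same Gram matrix as the simple roots. We obtain an automorphism of the root system $D_n$, and it lies in $W$ because $n>4$. Conjugation by it agrees with $\kappa$ on the simple reflections, and therefore on all reflections. After conjugating $\rho_0'$ we may assume that $\kappa$ is the identity. Then $r=r'$, and $\rho_0(w)^{-1}\rho_0'(w)$ commutes with every reflection. Hence
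$$\rho_0'=\chi\,\rho_0\quad\text{for a character }\chi\colon\pi_1(P)\to\{\pm1\}.$$

Among the points of $\Sigma$, the local monodromy of $\rho_0$ has order $3$ in $S_n$ only at $0$, and order $2$ only at $1$. The same holds for $\rho_0'$ at $\mu^{-1}(0)$ and $\mu^{-1}(1)$. So $\mu$ fixes $0$ and $1$. At the other points of $\Sigma$ both local monodromies are trivial, hence so is $\chi$. At the $t_k$ the character $\chi$ is trivial, because the negative of a reflection is not a reflection. By \eqref{local} we have $\chi(y_0)^3=1$, so $\chi(y_0)=1$. The loops around the punctures other than $1$ generate $\pi_1(P)$. Therefore $\chi=1$, and $(\Omega_0,r)\simeq(\Omega_0',r')$.

\smallskip
Lemma \ref{moebius} now shows that $\mu$ is the identity. So $X_t$ and $Y_t$ have isomorphic signed coverings, and are isomorphic.
\end{proof}

\begin{lemma}\label{regular}
Assume $(\ast)$ and $g=0$. Then $\psi$ is the identity and $X_t\simeq Y_t$.
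\end{lemma}

\begin{proof}
By Proposition \ref{ivhs}, $\varphi$ carries the kernel of $\ev_i$ for $X_t$ to the kernel of $\ev_i$ for $Y_{\psi(t)}$. Use $\varphi$ to identify the two spaces $H^{2,0}$. The two base curves become rational normal curves of degree $d-2$ in the same projective space, with the points $p_1,\dots,p_N$ in common. Such a curve is cut out by quadrics (for $d=3$ it is the whole space), and $N>2(d-2)$. So the two curves coincide. We obtain one family of curves $C_t$, with sections $p_i$, carrying two functions $J_X$ and $J_Y$.

Let $D_i$ be the lift of $\partial_i$ to the total space which annihilates $J_X$. By the local computation in Proposition \ref{ivhs}, it has a simple pole along $p_i$, is holomorphic elsewhere, and is tangent to the sections $p_k$ with $k\ne i$. The lift $D_i'$ of $\partial_i$ which annihilates $J_Y$ has the same properties. So $D_i-D_i'$ is a vector field on $C_t\simeq\PP^1$ with at most one simple pole and at least $N-1>3$ zeros. Hence $D_i=D_i'$.

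It follows that locally $J_Y=\mu(J_X)$, for an algebraic function $\mu$ which does not depend on $t$. The Riemann surface of $\mu$ is an intermediate covering of $J_X\colon C_t\to\PP^1$. It is not $C_t$, since the $t_i$ vary. By Lemma \ref{group}(1), $\mu$ is rational. It has degree one because $\deg J_X=\deg J_Y$. Evaluating at $p_i$ gives $\psi_i=\mu$, and comparing the ramification of $J_X$ and $J_Y$ shows that $\mu$ fixes $0$ and $1$. By Lemma \ref{moebius}, $J_X=J_Y$. Both surfaces are simple, so they differ by an unramified quadratic twist. On $\PP^1$ such a twist is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The Hodge numbers of $H^2$ determine the signature, hence $d$, and then $g$. So $Y$ has type $(g,d)$. Polarizable rational Hodge structures form a semisimple category, so $H(X)\simeq H(Y)$.

Let $S$ be the base of an algebraic family of simple surfaces which dominates a given component of $\cF_{g,d}$. Stratifying the space of Weierstrass equations, we also find finitely many smooth projective families, with bases $S'$, which contain all surfaces of type $(g,d)$, including those with constant $J$. We take $S$ and the $S'$ smooth and irreducible.

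We use the theorem of Cattani, Deligne and Kaplan \cite{CDK}: in a polarized variation of integral Hodge structure over a smooth algebraic variety, the Hodge classes of bounded self-intersection form an algebraic variety, finite over the base. Apply it to $\operatorname{Hom}(H(X),H(Y))$ on $S\times S'$. Up to scaling $\varphi$, the triples $(X,Y,\varphi)$, where $\varphi\colon H(X)\to H(Y)$ is an isomorphism of Hodge structures, then form countably many algebraic varieties, along which $\varphi$ is flat.

\smallskip
\emph{Claim. Let $Z$ be an irreducible subvariety of one of these varieties, and assume that $Z$ dominates $S$. Then $X_z\simeq Y_z$ for all $z$ in a dense Zariski open subset of $Z$.}
\smallskip

We shrink $Z$ whenever necessary. The branch values of $X_z$ define, locally, a submersion $t\colon Z\to\cB$. By Proposition \ref{ivhs}, for general $\omega\in H^{2,0}$ the map
\begin{equation}\label{rank}
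T_zZ\to H^{1,1},\qquad v\mapsto\bar\nabla_v\omega,
\end{equation}
has rank $N$. Through $\varphi$, the same holds for the family $Y_z$.

Suppose that the surfaces $Y_z$ have constant $J$. Along a level set of the resulting function on $Z$, the Hodge decomposition $\VV_\C=\VV^{1,0}\oplus\VV^{0,1}$ is flat. So $H^{2,0}$ stays in the flat isotropic subspace $H^1(C,\VV^{1,0})$ of $H(Y_z)_\C$. Then \eqref{rank} maps a subspace of codimension at most one into an isotropic subspace of $H^{1,1}$. Its rank is at most $N/2+1<N$, a contradiction. So $J$ is not constant. The family $Y_z$ has at least $N$ moduli, and by Lemma \ref{dense} its general member is simple.

The local period map of $Y_z$ factors through its branch values $s\colon Z\to\cB$, so $s$ is a submersion as well. We may thus assume that both $X_z$ and $Y_z$ lie in $\cH^\circ$. By Proposition \ref{ivhs}, the kernels of $dt$ and $ds$ both equal the kernel of the derivative of the period map. Hence $s=\psi(t)$ for a local biholomorphism $\psi$. The derivative of $\psi$ preserves the directions $v$ for which $\bar\nabla_v$ has rank one, and these are the coordinate axes. After relabelling, $s_i=\psi_i(t_i)$. Since $t_i$ and $s_i$ are algebraic functions on $Z$ with $dt_i\wedge ds_i=0$, the function $\psi_i$ is algebraic. So $(\ast)$ holds, and the Claim follows from Lemmas \ref{irregular} and \ref{regular}.

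\smallskip
By the Claim and Noetherian induction, in each of our countably many varieties the triples with $X\not\simeq Y$ lie in a closed subset which does not dominate $S$. A very general $X$ avoids the images of all these subsets.
\end{proof}

Consider finally the usual period map on $\cF_{g,d}$. It sends $X$ to the isomorphism class of the polarized integral Hodge structure on the orthogonal complement of the section and a fibre.

\begin{thm}
Let $g\ge0$ and $d\ge1$. The period map is injective on a dense Zariski open subset of $\cF_{g,d}$ if and only if $(g,d)$ is neither $(0,1)$ nor $(1,1)$.
\end{thm}

\begin{proof}
Let $d+g-1\ge2$. All isometries $H(X)\to H(Y)$ have the same self-intersection as elements of $\operatorname{Hom}(H(X),H(Y))$. So the integral Hodge isometries lie in finitely many of the varieties considered in the previous proof, and only a nowhere dense closed subset of $\cF_{g,d}$ has to be removed.

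Three types remain. For $(0,1)$ the period map is constant. For $(0,2)$ it is generically injective by the Torelli theorem for K3 surfaces \cite{PSS}. For $(1,1)$ it has degree larger than one by \cite{EGW}.
\end{proof}

\end{document}
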